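\documentclass{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\vA}{\mathcal{A}}
\newcommand{\vF}{\mathcal{F}}
\newcommand{\vM}{\mathcal{M}}
\newcommand{\vS}{\mathcal{S}}
\newcommand{\Fol}{\operatorname{Fol}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}

\title{The Euler class and finiteness of taut foliations up to deformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
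We prove that a hyperbolic rational homology $3$-sphere carries only finitely many co-oriented taut foliations up to deformation. On any closed hyperbolic $3$-manifold, the same holds for the taut foliations whose Euler class lies in the interior of the dual Thurston norm ball. The Euler class, which governs the passage from circular orderings to left orderings, therefore determines such a foliation up to finite ambiguity. The main step is a local theorem, valid on every closed oriented $3$-manifold: if a $C^0$ foliation has no invariant transverse measure, then every nearby foliation can be deformed to it through taut foliations.
\end{abstract}

\maketitle

\section{Introduction}

A foliation of a closed $3$-manifold $M$ by surfaces is {\it taut} if every leaf meets a closed transversal. The $L$-space conjecture \cite{BGW,Juhasz} predicts that an irreducible rational homology sphere has a co-oriented taut foliation exactly when its fundamental group is left-orderable. Circular orderings connect the two conditions. When $M$ is hyperbolic, the universal circle of a co-oriented taut foliation $\vF$ provides a circular ordering of $\pi_1(M)$, and the cohomology class of this ordering is the Euler class $e(\vF)\in H^2(M;\ZZ)$ \cite{CD,BH}. Clay and Ghaswala showed that such classes decide whether a circularly-orderable group is left-orderable.

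\begin{thm}\cite{CG}\label{thm:CG}
For $n\geq 2$, the group $G\times\ZZ/n\ZZ$ is circularly-orderable if and only if $G$ has a circular ordering whose class in $H^2(G;\ZZ)$ is divisible by $n$. The group $G$ is left-orderable if and only if this is so for every $n\geq 2$.
\end{thm}

This criterion sees a foliation only through its Euler class, and one would like to know how much is forgotten. Taut foliations usually come in continuous families, so the sensible objects to count are their deformation classes. These are not determined by the Euler class, or even by the homotopy class of the tangent plane field: see Bowden \cite{Bowden1} and Vogel \cite{Vogel}, and Mann \cite{Mann} for actions of surface groups on the circle. The phenomenon depends on tautness. If Reeb components are allowed, Eynard-Bontemps \cite{EB} showed that the homotopy class determines the connected component of a smooth foliation.

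\begin{problem}\label{prob:finite}
Does a closed hyperbolic $3$-manifold carry only finitely many taut foliations, up to deformation through taut foliations?
\end{problem}

Several coarser finiteness theorems are known. Kronheimer and Mrowka \cite{KM} proved that taut foliations realize finitely many homotopy classes of plane fields. For atoroidal manifolds, Gabai \cite{Gabai} proved that finitely many branched surfaces carry them all, and Colin, Giroux and Honda \cite{CGH} proved that there are finitely many tight contact structures up to isotopy. The last result restricts the contact structures that approximate taut foliations \cite{ET,Bowden2,KR}. Recent work of Massoni \cite{Massoni} and of Massoni and Zung \cite{MZ} uses contact structures to construct foliations and to study those transverse to a flow. We know of no earlier bound on the number of deformation classes.

\subsection{Main results}

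All foliations in this paper are topological and co-oriented. Deformation equivalence is defined in Section \ref{sec:conventions}; it allows isotopy and the Denjoy blow-up of leaves. We solve Problem \ref{prob:finite} for the hyperbolic manifolds on which the $L$-space conjecture has content.

\begin{thm}\label{thm:QHS}
A hyperbolic rational homology $3$-sphere carries only finitely many taut foliations up to deformation equivalence.
\end{thm}

Let $x$ be the Thurston norm on $H_2(M;\RR)$ and $x^*$ the dual norm. Every taut foliation satisfies $x^*(e(\vF))\leq 1$ \cite{Thurston}, and on a rational homology sphere $x^*(e(\vF))=0$. Theorem \ref{thm:QHS} is thus a special case of the following.

\begin{thm}\label{thm:main}
Let $M$ be a closed oriented hyperbolic $3$-manifold. The taut foliations $\vF$ of $M$ with $x^*(e(\vF))<1$ lie in finitely many deformation equivalence classes.
\end{thm}

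We deduce this by compactness from a local statement, which makes no assumption on the geometry of $M$.

\begin{thm}\label{thm:local}
Let $\vF$ be a foliation of a closed oriented $3$-manifold, transverse to a flow $\Phi$ and with no invariant transverse measure. Suppose that the foliations $\vF_k$ are transverse to $\Phi$ and converge to $\vF$. Then, for all large $k$, there is a deformation from $\vF_k$ to $\vF$ through taut foliations transverse to $\Phi$.
\end{thm}

Our methods leave Problem \ref{prob:finite} open when $x^*(e(\vF))=1$, which requires $b_1(M)>0$. The deformations we construct pass through topological foliations, even when their endpoints are smooth.

\subsection{Applications}

The circular ordering attached to $\vF$ satisfies the condition in Theorem \ref{thm:CG} for every $n$ precisely when $e(\vF)=0$. In that case the action on the universal circle lifts to the line and yields a left ordering. Theorem \ref{thm:main} applies to these foliations whatever the Betti number.

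\begin{cor}
On a closed oriented hyperbolic $3$-manifold, the taut foliations whose universal circle action lifts to the line lie in finitely many deformation equivalence classes.
\end{cor}

\subsection{Outline of the paper}

Section \ref{sec:prelims} encodes foliations as flat connections and proves a compactness statement. Interpolating between two nearby flat connections creates curvature, and the task is to remove it continuously. Section \ref{sec:sinks} constructs embedded strips with contracting holonomy, called sinks, which can be reached from every leaf. Section \ref{sec:local} moves the curvature along leaves into the sinks and absorbs it there, proving Theorem \ref{thm:local}. Theorem \ref{thm:main} is proved in Section \ref{sec:finite}.

Propagating a local change along leaves from a curve with attracting holonomy is an idea of Eliashberg and Thurston \cite{ET}, adapted to $C^0$ foliations in \cite{Bowden2,KR}. Pushing holonomy across the sectors of a branched surface into cycles appears in Li's construction of laminations \cite{Li}. We need such a procedure to work along a whole path, during which the fixed points of the holonomy may bifurcate. We achieve this with two families of sinks, each held fixed while it is in use.

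\section{Preliminaries}\label{sec:prelims}

Throughout, $M$ is a closed, connected, oriented $3$-manifold.

\subsection{Flows and deformations}\label{sec:conventions}

A {\it flow} is a smooth flow $\Phi$ without fixed points. Subsets made of orbit segments are called {\it vertical}, as are isotopies that move points along orbits. A foliation is {\it transverse} to $\Phi$ if $M$ is covered by flow boxes in which the plaques are the level sets of a continuous function that increases strictly along orbits. We write $\vF_k\to\vF$ if these functions can be chosen, on a common cover, to converge uniformly.

A {\it deformation} is a family $\vF_s$, $s\in[0,1]$, that locally admits foliation charts depending continuously on $s$. Isotopies are examples. Two foliations are {\it monotone equivalent} if, after Denjoy blow-ups and an isotopy, they contain a common lamination and both restrict to product foliations on its complementary regions (see \cite{Calegari} for background). Two taut foliations are {\it deformation equivalent} if they are related by a finite sequence of monotone equivalences and deformations through taut foliations. Monotone equivalence is needed only in Proposition \ref{prop:reduction}.

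We use three standard facts. A non-compact leaf meets a closed transversal. In a taut foliation, any two points are joined by a positively oriented transversal. The Euler class $e(\vF)$, which equals the Euler class $e(\Phi)$ of the normal bundle of a transverse flow, is unchanged by deformation and by monotone equivalence. An {\it invariant measure} always means a non-zero, locally finite transverse measure invariant under holonomy. A foliation with no invariant measure has no compact leaf, so it is taut.

\subsection{Sections and connections}

A {\it section} of $\Phi$ is a compact smooth surface $P$, transverse to $\Phi$, whose interior meets every forward and every backward orbit. It may be disconnected, and we take $\partial P$ in general position with respect to the flow. The orbit segments between consecutive points of $\inte P$ are the {\it fibres}. Cutting $M$ along $P$ and collapsing each fibre produces a branched surface $B$, whose branch locus consists of the fibres that meet $\partial P$. Let $\Fol(\Phi,P)$ be the set of foliations transverse to $\Phi$ for which every component of $P$ lies in a leaf.

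Choose a simplicial triangulation of $B$ with the branch locus in its $1$-skeleton. Write $I_b$ for the fibre over a vertex $b$. Over each edge or triangle $t$ lies a prism $t\times[0,1]$, with top and bottom in $P$. If $b$ is a vertex of $t$, this prism meets $I_b$ in a subinterval $I_b^t$. The prism over an edge of the branch locus is divided by $\partial P$ into two rectangles.

\begin{defn}
A {\it connection} $A$ assigns to each oriented edge $\eps$, from $b$ to $b'$, an increasing homeomorphism $A_\eps\colon I_b^\eps\to I_{b'}^\eps$. We require that reversing $\eps$ inverts $A_\eps$, and that $A_\eps(I_b^f)=I_{b'}^f$ for each triangle $f$ containing $\eps$. The {\it curvature} of $A$ on $f$ is the homeomorphism $\Omega_f$ of $I_b^f$ obtained by composing these maps around $f$, starting at a chosen vertex $b$. The connection is {\it flat} if every $\Omega_f$ is the identity.
\end{defn}

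Connections carry the uniform topology. After orienting each edge and parametrizing the fibres by flow time, we can interpolate linearly between any two of them. The leaves of a foliation in $\Fol(\Phi,P)$ cross each prism as graphs, so its holonomy along the edges is a flat connection.

\begin{lem}\label{lem:realize}
\begin{enumerate}
\item Every flat connection $A$ is the connection of a foliation $\vF(A)\in\Fol(\Phi,P)$ that depends continuously on $A$.
\item Suppose the connections of two foliations in $\Fol(\Phi,P)$ are conjugate by homeomorphisms of the fibres $I_b$ that fix their points on $P$. Then the foliations are vertically isotopic.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), join each $y$ to $A_\eps(y)$ by a straight segment in the prism over $\eps$, treating the two rectangles separately if $\eps$ is in the branch locus. By flatness, these segments close up to an increasing family of graphs over the boundary of each triangle. Cone each graph to the point over the barycentre that has the same height as its initial vertex. The resulting discs foliate the prisms and agree on common faces, so they foliate $M$. Each step is continuous in $A$.

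For (2), extend the given homeomorphisms over each prism by sending plaques to plaques and preserving fibres. This gives a homeomorphism of $M$ that fixes $P$ and takes one foliation to the other. Linear interpolation along the fibres joins it to the identity.
\end{proof}

The next proof uses the averaging trick of Deroin, Kleptsyn and Navas \cite{DKN}.

\begin{prop}\label{prop:compact}
Every sequence in $\Fol(\Phi,P)$ has a subsequence which, after vertical isotopies, converges to a foliation in $\Fol(\Phi,P)$.
\end{prop}
\begin{proof}
Let $d$ be the largest valence of a vertex, and put $\theta=1/(2d)$. Given a flat connection $A$ and an edge path $w$ starting at $b$, let $A_w$ be the corresponding composition, defined on a possibly empty subinterval of $I_b$. Define a measure on $I_b$ by
\[
\nu=\sum_w\theta^{|w|}A_w^*(\text{length}),
\]
where the sum includes the trivial path. This measure has no atoms and dominates length, and its mass is bounded independently of $A$. Moreover, $\nu(A_\eps E)\leq\theta^{-1}\nu(E)$ for every oriented edge $\eps$ and Borel set $E\subset I_b^\eps$.

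Reparametrize each piece of $I_b$ between consecutive points of $P$ so that $\nu$ becomes a constant multiple of length. This conjugates $A$ to a flat connection whose maps are bi-Lipschitz, with a constant independent of $A$. Such connections form a compact set by the Arzel\`a--Ascoli theorem. Now apply Lemma \ref{lem:realize}.
\end{proof}

\section{Sinks}\label{sec:sinks}

In this section and the next, $\vF$, $\vF_k$ and $\Phi$ are as in Theorem \ref{thm:local}.

\subsection{A section made of discs}

\begin{lem}\label{lem:discs}
After vertical isotopies of $\vF$ and the $\vF_k$, there is a section $P$ with the following properties.
\begin{enumerate}
\item The components of $P$ are discs, and $\vF\in\Fol(\Phi,P)$.
\item Every foliation in $\Fol(\Phi,P)$ is taut.
\item For large $k$, the foliation $\vF_k$ agrees with $\vF$ on a fixed neighbourhood of $P$, and we still have $\vF_k\to\vF$.
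\end{enumerate}
\end{lem}
\begin{proof}
By compactness, finitely many small plaques of $\vF$, lying in distinct leaves, meet every forward and backward orbit in their interiors. Since $\vF$ is taut, we can join these plaques cyclically by positive transversals. Approximate each transversal by a staircase of positive orbit segments and short leafwise paths, the latter in further distinct leaves. Add a small plaque around each short path. Put the boundaries of all the plaques in general position, and apply one vertical isotopy to all the foliations to make these plaques smooth. Their union $P$ satisfies (1).

Any disc of $P$ can be reached from any other by a chain of positive orbit segments joining discs. For a foliation in $\Fol(\Phi,P)$, every fibre therefore extends to a loop made of positive orbit segments and leafwise paths. Such a loop can be tilted to a closed transversal, proving (2).

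For (3), enclose the discs in disjoint flow boxes in which $\vF$ is horizontal. For large $k$, the plaques of $\vF_k$ through the central vertical of a box are almost horizontal graphs. The vertical map that straightens them tends to the identity as $k\to\infty$. Cut it off near the boundary of the box by linear interpolation.
\end{proof}

Fix this section, and a piecewise linear structure on its branched surface $B$. If $L$ is a leaf of $\vF$, then $L\sm P$ is connected, because $P$ is a finite union of discs. It inherits a piecewise linear structure from $B$, and we take all paths in leaves to be piecewise linear.

\subsection{Spiralling annuli}

The following is a $C^0$ form of a dichotomy that goes back to Sacksteder \cite{Sacksteder}; compare \cite{Bowden2,KR}.

\begin{lem}\label{lem:annulus}
Let $\vM$ be a minimal set of $\vF$. There is an embedded vertical annulus $\vA\subset M\sm P$ such that:
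\begin{enumerate}
\item one boundary component $\gamma$ of $\vA$ is a closed curve in a leaf of $\vM$;
\item the leaves of $\vF$ meet $\vA\sm\gamma$ in curves that spiral onto $\gamma$;
\item $\vM$ meets $\vA\sm\gamma$ arbitrarily close to $\gamma$.
\end{enumerate}
In addition, $\vF$ has only finitely many minimal sets.
\end{lem}
\begin{proof}
Call a compact vertical interval {\it rich} if its interior meets $\vM$. A rich interval contains infinitely many points of $\vM$, since $\vM$ is not a compact leaf. For intervals $I$ and $I'$, let $N(I,I')$ be the supremum of the number of pairwise disjoint holonomy images of $I$ in $I'$.

Suppose that $N(I,I')$ is finite whenever $I$ is rich. Fix a rich interval $I_0$. By minimality, there are rich intervals $I_j$ with $N(I_j,I_0)\geq j$. The function $N(I_j,\cdot)$ is invariant under holonomy, and it is additive on adjacent intervals up to an error of $1$. Every point lies inside an interval that either misses $\vM$ or has a holonomy image in $I_0$. Hence, for each $I'$, the ratios $N(I_j,I')/N(I_j,I_0)$ are bounded in $j$. Their limit along a non-principal ultrafilter is an additive, holonomy-invariant function of $I'$ that equals $1$ on $I_0$. The associated Stieltjes measure is an invariant measure, a contradiction.

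So some rich interval $I$ has holonomy images of arbitrarily small length. These accumulate at a point of $\vM$, and a neighbourhood of that point has a holonomy image in $\inte I$. We obtain a holonomy map $g\colon I\to\inte I$ whose image is so short that it misses some $y\in\vM\cap I$. The points $g^j(y)$ are distinct and converge to a fixed point of $g$ in $\vM$. Thus a leaf $L\subset\vM$ contains a loop whose holonomy germ acts non-trivially on $\vM$. Push this loop off $P$. Every loop in a surface is a product of conjugates of simple loops, so some simple closed curve in $L\sm P$ has the same property.

Take a thin embedded vertical annulus around this curve, disjoint from $P$, and let $h$ be the return map of a vertical segment in it. Choose $y\in\vM$ close to the curve with $h(y)\neq y$. Replacing $h$ by its inverse if necessary, assume that $h$ moves $y$ towards the curve. Then $h^j(y)$ converges to a fixed point of $h$ in $\vM$. Let $\gamma$ be the closed leafwise curve through this point, and let $\vA$ be a thin collar of $\gamma$ in the annulus, on the side containing $y$. Then (1)--(3) hold.

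Finally, suppose that points $z_j$ of pairwise distinct minimal sets converge to $z$. The closure of the leaf of $z$ contains a minimal set $\vM$, so this leaf crosses the interior of the corresponding annulus. The same is then true of the leaf of $z_j$ for large $j$. By (2), all these leaves accumulate on $\vM$, which is impossible.
\end{proof}

\subsection{Construction of sinks}

\begin{defn}
A {\it sink} consists of a closed path $c$ in $B$ and a compact interval $J$ in the fibre over its base point, satisfying two conditions.
\begin{enumerate}
\item The lifts of $c$ to leaves of $\vF$, starting in $J$, exist and avoid $P$. Their holonomy $g_\vF$ satisfies $g_\vF(J)\subset\inte J$.
\item These lifts sweep out a vertical rectangle that is embedded, except that its final side $g_\vF(J)$ lies in its initial side $J$.
\end{enumerate}
We call this rectangle the {\it strip}. The union of the lifts starting in $g_\vF(J)$ is the {\it core}, and $\inte J\sm g_\vF(J)$ is the {\it mouth}.
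\end{defn}

The core is a compact set disjoint from the mouth. We will have to leave the cores unchanged, so it matters that they cut off no part of any leaf.

\begin{prop}\label{prop:sinks}
There are finite families $\vS_1$ and $\vS_2$ of sinks, all with pairwise disjoint strips, having the following property. Let $\Pi$ be the union of all their cores, and let $i\in\{1,2\}$. Then every point of $M\sm(P\cup\Pi)$ is joined to the mouth of a sink in $\vS_i$ by a leafwise path that avoids $P\cup\Pi$.
\end{prop}
\begin{proof}
Choose disjoint neighbourhoods of the finitely many minimal sets. We construct one sink of each family in each neighbourhood. Fix a minimal set $\vM$, take $\vA$ and $\gamma$ from Lemma \ref{lem:annulus} with $\vA$ thin, and let $L$ be the leaf containing $\gamma$.

Since $L$ is dense in $\vM$, it meets the interior of $\vA$. Take a path in $L\sm P$ from $\gamma$ to that interior, in general position with respect to $\vA$. From it we extract an embedded arc $\sigma$ that runs from a point $p\in\gamma$ to a point $w\in\inte\vA$ and meets $\vA$ only at these two points, transversely. By sliding its initial point along $\gamma$, arrange that $p$ and $w$ lie on the same vertical segment $\tau$ of $\vA$. The arcs parallel to $\sigma$ that start at points of $\tau$ near $p$ sweep out an embedded vertical rectangle. This rectangle avoids $P$ and meets $\vA$ only in its two ends. We also write $\sigma$ for its holonomy, so $\sigma(p)=w$.

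Let $h$ be the return map of $\tau$ along the spirals, so that $h^n(y)\to p$. Choose a small interval $J^*\subset\tau$, with $w$ in its interior, such that the intervals $h^n(J^*)$ for $n\geq 0$ are pairwise disjoint. For large $n$ and $y\in J^*$, let $c_n(y)$ be the leafwise path that starts at $y$, makes $n$ turns around $\vA$, and then runs parallel to $\sigma$. It ends at $g_n(y)$, where $g_n=\sigma h^n$. The intervals
\[
J_n=g_n(J^*)
\]
are pairwise disjoint, do not contain $w$, and converge to $w$. In particular, $J_n\subset\inte J^*$ for large $n$, and so $g_n(J_n)\subset\inte J_n$.

Fix a large $m$. The paths $c_m(y)$ with $y\in J_m$ define a sink, which we put in $\vS_1$. The paths $c_{m+2}(y)$ with $y\in J_{m+2}$ define a sink, which we put in $\vS_2$. The two strips are embedded and disjoint, because the $h^n(J^*)$ are disjoint and $J_m\cap J_{m+2}=\emptyset$. For $m$ large, all the paths $c_n(y)$ with $n\geq m-1$ lie in the chosen neighbourhood of $\vM$.

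Put $V=\inte J^*\sm(J_m\cup J_{m+2})$. If $y\in V$, then $c_m(y)$ and $c_{m+2}(y)$ avoid $P\cup\Pi$ and end in the two mouths. It therefore suffices to join an arbitrary point $z\notin P\cup\Pi$ to the set $V$ belonging to some minimal set. Each $V$ is open in its vertical segment and contains the point $w\in\vM$. Since the closure of a leaf contains a minimal set, some leafwise path runs from $z$ to one of the sets $V$ and avoids $P$. If it avoids $\Pi$, we are done.

Otherwise, stop just before it first meets $\Pi$. A leaf meets a core in disjoint embedded curves, each of which continues forwards indefinitely as a concatenation of paths $c_n(y)$. Here $n$ is $m$ or $m+2$, and $y\in g_n(J_n)$. Travel alongside the curve we have reached until one such path $c_n(y)$ begins. By symmetry, suppose that $\sigma$ leaves $\vA$ to the right. There are two cases.

{\bf Case 1.} ({\it We are on the right of $c_n(y)$}): Continue for $n-1$ turns. At this point $c_{n-1}(y)$ branches off to the right, and we follow it to $J_{n-1}$.

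{\bf Case 2.} ({\it We are on the left of $c_n(y)$}): Continue for $n$ turns. At this point $c_n(y)$ turns right and $c_{n+1}(y)$ branches off on its left. We follow the latter to $J_{n+1}$.

After branching off, these paths avoid $P\cup\Pi$. Since $n\pm1\notin\{m,m+2\}$, they end in $V$.
\end{proof}

\section{Deforming nearby foliations}\label{sec:local}

Triangulate $B$ so that the closed paths of all the sinks are edge paths. Subdivide until no triangle contains two distinct base points of sinks. When a triangle contains such a base point, we use it to define the curvature. Let $A$ be the connection of $\vF$, and let $\Pi_i$ be the union of the cores in $\vS_i$.

A {\it cell} is a pair $(f,y)$, where $f$ is a triangle with chosen vertex $b$ and $y\in\inte I_b^f$. We picture it as the plaque of $\vF$ over $f$ through $y$. Curvature is {\it supported} in a set of cells if the support of each $\Omega_f$ lies in that set. Two cells are {\it adjacent} if their plaques share a side that is not contained in $P\cup\Pi$. Adjacent cells lie over different triangles.

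For each sink, take the cells immediately to the left of the first edge of its strip, at levels $y$ in its mouth. Let $U_i$ be the set of these cells for the sinks in $\vS_i$. The sets $U_1$ and $U_2$ are open and disjoint. Putting the paths of Proposition \ref{prop:sinks} in general position, we find that every cell is joined to each $U_i$ by a chain of adjacent cells.

Each core is a finite union of vertical rectangles over edges. We say that two connections {\it agree on a core} if their edge maps agree on the initial sides of these rectangles, using a fixed orientation of each edge.

\subsection{Moving curvature into the sinks}

\begin{lem}\label{lem:transport}
Let $C$ be a compact set of cells and let $i\in\{1,2\}$. There is a compact set $C'\subset U_i$ and a continuous map $(A',\lambda)\mapsto T_\lambda(A')$ with values in the space of connections. It is defined for $\lambda\in[0,1]$ and for all $A'$ close to $A$ whose curvature is supported in $C$, and it has these properties.
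\begin{enumerate}
\item $T_\lambda(A')=A'$ if $A'$ is flat or $\lambda=0$.
\item $T_\lambda(A')$ agrees with $A'$ on $\Pi$.
\item The curvature of $T_\lambda(A')$ is supported in $C\cup C'$, and in $C'$ when $\lambda=1$.
\end{enumerate}
\end{lem}
\begin{proof}
Call a cell $(f,y)$ {\it movable} if there are a neighbourhood $K$ of $y$, a compact set $C_0\subset U_i$, and an operation of the following kind. Its inputs are any connection close to $A$ and any homeomorphism $\kappa$ close to the identity and supported in $K$. It changes the connection continuously, does not change it on $\Pi$, and does nothing if $\kappa=\id$. Its effect on the curvature is to replace $\Omega_f$ by $\kappa\Omega_f$, and then to multiply the curvatures on the left by homeomorphisms supported in $C_0$.

A cell of $U_i$ is movable, by the operation that does nothing. Suppose that $(f,y)$ is adjacent to a movable cell $(f',y')$ across a side lying over $\eps$. Replace $A_\eps$ by $kA_\eps$, where $k$ is supported near the endpoint of that side. For small supports this gives a connection, unchanged on $\Pi$, and only the curvatures on $f$ and $f'$ are affected. Each of $\Omega_f$ and $\Omega_{f'}$ is a word containing $A_\eps^{\pm1}$ exactly once. Hence each is multiplied on the left by a conjugate of $k^{\pm1}$, the conjugator being a product of edge maps.

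We can therefore choose $k$ so that $\Omega_f$ becomes $\kappa\Omega_f$. Then $\Omega_{f'}$ becomes $\kappa'\Omega_{f'}$, where $\kappa'$ is conjugate to $\kappa^{\pm1}$. The conjugator is close to the corresponding map for $A$, which takes $y$ to $y'$. If $K$ is small enough, we can apply the operation for $(f',y')$ to $(\kappa')^{-1}$. This shows that $(f,y)$ is movable. By induction along chains, every cell is movable.

Cover $C$ by the interiors of finitely many of the neighbourhoods $K$. For each triangle $f$, put
\[
\kappa_f=(1-\lambda)\,\id+\lambda\,\Omega_f^{-1}.
\]
This homeomorphism is close to the identity and supported in $C$. It factors, continuously in $\kappa_f$, as a product of a fixed number of homeomorphisms, each supported in one of the sets $K$ and each trivial when $\kappa_f$ is. To see this, fix a fine subdivision of $I_b^f$. First use piecewise linear maps, supported in small disjoint intervals around the subdivision points, to make $\kappa_f$ fix those points. Then split what remains at those points.

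Apply the operations to all the factors in turn, and call the result $T_\lambda(A')$. Properties (1) and (2) are immediate. The new curvature on $f$ is $u_f\kappa_f\Omega_f$, where $u_f$ is a product of homeomorphisms supported in the sets $C_0$, each conjugated by a map close to the identity. Thus $u_f$ is supported in a fixed compact set $C'\subset U_i$. Also $\kappa_f\Omega_f$ is supported in $C$ and is trivial for $\lambda=1$. This proves (3).
\end{proof}

Since $T_\lambda(A)=A$, continuity shows that $T_\lambda(A')$ tends to $A$, uniformly in $\lambda$, as $A'$ does.

\subsection{Absorbing curvature}

\begin{lem}\label{lem:absorb}
Fix a compact set $C\subset U_1\cup U_2$. Let $A_s$ be a path of connections, all sufficiently close to $A$, with curvature supported in $C$. Suppose that, for each sink, the parameter interval is the union of two closed intervals: on one the curvature at the mouth is trivial, and on the other $A_s$ is independent of $s$ on the core. Then there is a path of flat connections that equals $A_s$ whenever $A_s$ is flat.
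\end{lem}
\begin{proof}
Consider one sink, with interval $J$ and edge path $\eps_1,\dots,\eps_l$. We suppress $s$ from the notation. Let $G_j$ be the composition of the maps of $A_s$ along the first $j$ edges. Put $J_j=G_j(J)$ and $g=G_l$. Since $A_s$ is close to $A$, we have $J_l=g(J)\subset\inte J$, and the intervals $J_0=J,J_1,\dots,J_{l-1}$ are pairwise disjoint in $M$. They also avoid $P$ and the corresponding intervals of the other sinks.

Let $\widehat G\colon J\to J_1$ be the composition along the other two sides of the triangle on the left of the first edge of the strip. Put $\kappa=\widehat G^{-1}G_1$. Up to inversion, this is the curvature at the mouth. It is supported in a fixed compact subset of $\inte J\sm g_\vF(J)$, and hence in $\inte J\sm g(J)$. The intervals $g^n(J)$ are nested, so the homeomorphisms $g^n\kappa g^{-n}$, extended by the identity, have disjoint supports. Therefore
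\[
H=\prod_{n\geq0}g^n\kappa g^{-n}
\]
is a homeomorphism of $J$. Define $H_j=G_jHG_j^{-1}$ on $J_j$ for $1\leq j\leq l$, and let $H_0$ be $H_l$ extended to $J$ by the identity. Each $H_j$ is the identity near the ends of its interval. Since $H_0\kappa=H$, we have
\begin{equation}\label{eq:glue}
H_1\widehat G H_0^{-1}=G_1,\qquad H_j(A_s)_{\eps_j}H_{j-1}^{-1}=(A_s)_{\eps_j}\quad(2\leq j\leq l)
\end{equation}
on $J_0$ and $J_{j-1}$, respectively.

Cut along the strip, so that each of its edges and vertex intervals has a left copy and a right copy. On the left copy of the first edge, replace $G_1$ by $\widehat G$. This removes the curvature at the mouth and affects no other cell. Next, change coordinates by $H_j$ on the left copy of each $J_j$, modifying all the incident edge maps accordingly. This only conjugates curvatures. By \eqref{eq:glue}, the maps on the left copies of the edges now equal those on the right copies, so we may glue back. The only edge maps that have changed are those leaving the strip on its left.

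The strips are disjoint, so we can do this for all the sinks at once. The result is a flat connection, which is $A_s$ itself if $A_s$ was flat.

It remains to check that $H$ is continuous in $s$. Where $\kappa$ is trivial, so is $H$. Consider the interval of parameters on which $A_s$ is constant on the core. Choose a compact interval $J'$ with
\[
g_\vF^2(J)\subset\inte J'\subset J'\subset\inte g_\vF(J).
\]
Because $A_s$ is close to $A$, the images of $J'$ along the edge path stay within the core. Hence $g|_{J'}$ is independent of $s$. Closeness also gives $g(J')\subset J'$ and $g^2(J)\subset J'$. Put $J_\infty=\bigcap_n g^n(J')$. The product of the factors of $H$ with $n\geq N+2$ is supported in the closure of $g^N(J')\sm J_\infty$ and fixes $J_\infty$. That difference consists of two intervals, independent of $s$, whose lengths tend to zero as $N\to\infty$. So the product defining $H$ converges uniformly in $s$. Its finite partial products are continuous in $s$, and hence so is $H$.
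\end{proof}

\subsection{Proof of the local theorem}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $k$ be large, and let $A'$ be the connection of $\vF_k$. By Lemma \ref{lem:discs}, it is close to $A$ and agrees with $A$ on a fixed neighbourhood of $P$. The sets $\Pi_1$, $\Pi_2$ and $P$ are compact and disjoint. There is therefore a connection $A''$, close to $A$, that agrees with $A'$ on $\Pi_1$, and with $A$ on $\Pi_2$ and on a fixed neighbourhood of $P$. To construct it, use $A'$ on $\Pi_1$, use $A$ outside a small neighbourhood of $\Pi_1$, and interpolate affinely across the gaps in each fibre.

Define a path $A_s$, $s\in[0,3]$, which runs linearly from $A'$ to $A''$ on $[0,1]$, stays at $A''$ on $[1,2]$, and runs linearly from $A''$ to $A$ on $[2,3]$. It is constant on $\Pi_1$ for $s\leq2$, and on $\Pi_2$ for $s\geq1$. Each $A_s$ agrees with $A$ near $P$, so its curvature is supported in a compact set of cells $C$ that is independent of $k$ and $s$.

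Apply Lemma \ref{lem:transport} to $C$ and $U_1$, obtaining a map $T^{(1)}$ and a compact set $C_1\subset U_1$. Apply it again to $C_1$ and $U_2$, obtaining $T^{(2)}$ and $C_2\subset U_2$. Let $\lambda(s)$ equal $0$ on $[0,1]$, $s-1$ on $[1,2]$, and $1$ on $[2,3]$. For large $k$, the path
\[
\widetilde A_s=T^{(2)}_{\lambda(s)}\bigl(T^{(1)}_1(A_s)\bigr)
\]
is defined and is as close to $A$ as we wish. It runs from $A'$ to $A$, and it agrees with $A_s$ on $\Pi$. Its curvature is supported in $C_1\cup C_2$, is trivial in $U_2$ for $s\leq1$, and is trivial in $U_1$ for $s\geq2$.

These are the hypotheses of Lemma \ref{lem:absorb}, which gives a path of flat connections from $A'$ to $A$. By Lemma \ref{lem:realize}, there is a deformation from $\vF_k$ to $\vF$ within $\Fol(\Phi,P)$. Every foliation in it is taut by Lemma \ref{lem:discs}(2).
\end{proof}

\begin{cor}\label{cor:section}
Let $P$ be any section of a flow $\Phi$. If no foliation in $\Fol(\Phi,P)$ has an invariant measure, then $\Fol(\Phi,P)$ meets only finitely many deformation equivalence classes.
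\end{cor}
\begin{proof}
Otherwise it contains a sequence of pairwise inequivalent foliations. By Proposition \ref{prop:compact}, we may assume that the sequence converges in $\Fol(\Phi,P)$. This contradicts Theorem \ref{thm:local}.
\end{proof}

\section{Finiteness and the Euler class}\label{sec:finite}

\subsection{Essential branched surfaces}

From now on $M$ is hyperbolic. We follow the terminology of Gabai and Oertel \cite{GO}. In particular, $N(B)$ is a fibred neighbourhood of a branched surface $B$, with horizontal boundary $\partial_hN(B)$ and vertical boundary $\partial_vN(B)$. We quote two results.

\begin{thm}\cite[Section 6]{Gabai}\label{thm:Gabai}
There are finitely many essential branched surfaces in $M$ such that every nowhere dense essential lamination, possibly after splitting finitely many leaves, is isotopic to a lamination fully carried by one of them.
\end{thm}

\begin{thm}\cite{GO}\label{thm:GO}
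An essential branched surface $B$ has no disc of contact, and every lamination $\Lambda$ that it fully carries is essential. The leaves of $\Lambda$ are $\pi_1$-injective and none is a sphere. No non-degenerate arc in a fibre of $N(B)$, with endpoints on $\Lambda$, is homotopic into a leaf relative to its endpoints.
\end{thm}

\begin{prop}\label{prop:reduction}
There are finitely many flows $\Phi_j$, with sections $P_j$, such that:
\begin{enumerate}
\item every taut foliation of $M$ is monotone equivalent to a foliation in some $\Fol(\Phi_j,P_j)$;
\item every compact leaf of a foliation in $\Fol(\Phi_j,P_j)$ has genus at least two.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\vF$ be taut. Splitting it along a countable dense family of leaves gives a nowhere dense essential lamination $\Lambda$. Its completed complementary regions are products $L\times[0,1]$. After an isotopy and further splitting, $\Lambda$ is fully carried by one of the branched surfaces $B$ of Theorem \ref{thm:Gabai} and contains $\partial_hN(B)$.

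By Theorem \ref{thm:GO}, an arc of a fibre that crosses a complementary region runs from $L\times\{0\}$ to $L\times\{1\}$. The co-orientation of $\Lambda$ therefore orients the fibres of $N(B)$. Also, each annulus of $\partial_vN(B)$ runs from one side of its complementary region to the other.

Suppose such an annulus is compressible in that region. Then its boundary circles bound discs in $L\times\{0\}$ and $L\times\{1\}$. Since $B$ has no disc of contact, these discs begin on the side away from $N(B)$ and contain no other boundary circle of $\partial_vN(B)$. By irreducibility, the annulus cuts off a component $D^2\times[0,1]$ of the exterior of $N(B)$. The remaining annuli are incompressible, so they are simultaneously isotopic to product annuli in $L\times[0,1]$ \cite{Waldhausen}. Thus every component of the exterior is a product $S\times[0,1]$, with $\partial S\times[0,1]$ in $\partial_vN(B)$.

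Extend the oriented fibres of $N(B)$ over these products to obtain a flow $\Phi$. Let $P$ be the union of the middle surfaces $S\times\{1/2\}$. Then $P$ is a section whose branched surface is $B$. The pair $(\Phi,P)$ can be chosen to depend only on $B$ and its co-orientation, so finitely many pairs suffice. The complementary regions of $\Lambda$ are now fibred by orbit segments. Fill each with a product foliation transverse to $\Phi$, whose middle leaf contains the components of $P$ in that region. The result lies in $\Fol(\Phi,P)$ and is monotone equivalent to $\vF$. This proves (1).

Conversely, take any foliation in $\Fol(\Phi,P)$ and split it along the leaves containing $P$. This gives a lamination fully carried by $B$. By Theorem \ref{thm:GO}, a compact leaf is $\pi_1$-injective and is not a sphere. It is orientable and $M$ is hyperbolic, so its genus is at least two.
\end{proof}

\subsection{Excluding invariant measures}

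\begin{lem}\label{lem:nomeasure}
Let $(\Phi,P)$ be one of the pairs in Proposition \ref{prop:reduction}. If $x^*(e(\Phi))<1$, then no foliation in $\Fol(\Phi,P)$ has an invariant measure.
\end{lem}
\begin{proof}
A closed surface $S$ transverse to $\Phi$, oriented by the flow, satisfies $\langle e(\Phi),[S]\rangle=\chi(S)$. It has no sphere component. Indeed, such a sphere would bound a ball, and the flow would have a fixed point in that ball. Hence
\[
x([S])\leq-\chi(S)=|\langle e(\Phi),[S]\rangle|.
\]
Since $M$ is hyperbolic, $x$ is a norm. So $x^*(e(\Phi))\geq1$ as soon as there is such a surface with $[S]\neq0$. We show that an invariant measure for a foliation $\vF\in\Fol(\Phi,P)$ provides one.

If $\vF$ has a compact leaf, smooth it to a surface $S$ transverse to $\Phi$. Then $\chi(S)<0$ by Proposition \ref{prop:reduction}(2), and so $[S]\neq0$.

Otherwise $\vF$ is taut, and the measure has no atoms. The masses of the fibres are non-negative weights on the sectors of $B$ that satisfy the branch equations. They define a class in $H_2(M;\RR)$. This class is non-zero, since it pairs positively with a closed transversal meeting the support of the measure. The non-negative solutions of the branch equations form a rational polyhedral cone. Some non-negative integral solution therefore also defines a non-zero class. It determines a closed surface $S$ carried by $B$, which is transverse to $\Phi$ and has $[S]\neq0$.
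\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:QHS} and \ref{thm:main}]
Let $\vF$ be taut, with $x^*(e(\vF))<1$. By Proposition \ref{prop:reduction}, it is monotone equivalent to a foliation in one of finitely many sets $\Fol(\Phi_j,P_j)$, and then $e(\Phi_j)=e(\vF)$. By Lemma \ref{lem:nomeasure}, no foliation in this set has an invariant measure, and in particular all are taut. Corollary \ref{cor:section} shows that the set meets finitely many deformation equivalence classes. This proves Theorem \ref{thm:main}. If $M$ is a rational homology sphere, then $H^2(M;\RR)=0$, so every taut foliation satisfies the hypothesis. This proves Theorem \ref{thm:QHS}.
\end{proof}

The same argument shows where any failure of finiteness in Problem \ref{prob:finite} must occur. An infinite sequence of inequivalent taut foliations of a closed hyperbolic manifold has a subsequence which, after monotone equivalences, converges to a foliation with an invariant measure. What remains is therefore a local question.

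\begin{quest}
Let $\vF$ be a taut foliation of a closed hyperbolic $3$-manifold, and suppose that $\vF$ has an invariant measure. Do the taut foliations close to $\vF$ lie in finitely many deformation equivalence classes?
\end{quest}

\end{document}
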